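# A polynomial bound for the torsion of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-cuspidal point of $X_1(N)$ has degree $\gg N^{1/3}/\log N$. Hence the torsion subgroup of an elliptic curve over a number field of degree $d$ has exponent $O_\varepsilon(d^{3+\varepsilon})$ and order $O_\varepsilon(d^{4+\varepsilon})$. This proves the conjecture that the bound in Merel's theorem can be taken polynomial in $d$.

## 1. Introduction

Padurariu and Saia [PS] study low-degree points on quotients of Shimura curves. As for modular curves, the aim is to understand the torsion of the abelian varieties being parametrized, and a basic tool is Abramovich's gonality bound [Ab]. For $X_1(N)$, that bound shows that there can be infinitely many points of degree $d$ only if $N\ll\sqrt d$. It says nothing about isolated points. To bound torsion one must know how small the degree of *any* non-cuspidal point can be. We treat this question for elliptic curves, the case of quaternion discriminant $1$.

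**Previous results.** Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Merel [Me], after Mazur and Kamienny, bounded $\#E(K)_{\rm tors}$ in terms of $d$. The best general bounds are exponential:

- a prime dividing $\#E(K)_{\rm tors}$ is at most $(3^{d/2}+1)^2$ (Oesterlé; see [DKSS]);
- a point of prime power order has order at most $129(5^d-1)(3d)^6$ (Parent [Pa1]).

Yap's recent proof of Merel's theorem [Ya] also uses Kamienny's formal immersion criterion, and gives no new bound.

It is a well-known conjecture that $\#E(K)_{\rm tors}=O(d^B)$ for some $B$; see [CP, §1.1]. This was known only for restricted classes of curves, such as those with integral $j$-invariant [HS], with bounded Szpiro ratio [Pe], with rational $j$-invariant [CP, Bo], or in a fixed isogeny class [Ge]. We prove it in general.

**Theorem 1.** *There is an absolute constant $c_0>0$ such that, for all $N\ge2$, every non-cuspidal point of $X_1(N)$ has degree at least $c_0N^{1/3}/\log N$ over $\mathbb Q$.*

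**Corollary 2.** *For every elliptic curve $E$ over every number field $K$ of degree $d$,*
$$\exp E(K)_{\rm tors}\ll (d\log 2d)^3,\qquad \#E(K)_{\rm tors}\ll d^4(\log 2d)^3\log\log 3d,$$
*with absolute implied constants.*

Indeed, write $E(K)_{\rm tors}\cong\mathbb Z/a\times\mathbb Z/N$ with $a\mid N$. Theorem 1 bounds $N$, and the Weil pairing gives $\varphi(a)\le d$. We do not claim that the exponents are optimal. The expected bound for the order is $d\log\log d$ [CP].

**Method.** The exponential loss in earlier proofs comes from reduction modulo a small prime. We use the Néron–Tate pairing instead. Let $x$ have small degree, and let $u$ be the sum of its conjugates in the Jacobian. By Kato's theorem, the operator $\mathcal L=\sum T_n/n$ kills $u$. We expand $\langle\mathcal Lu,x\rangle$ by an approximate functional equation and show that the term $\langle x,x\rangle$ outweighs all the others. This needs two-sided bounds for the pairing of distinct points. The upper bound is a form of Mumford's gap principle [Mu], uniform in $N$. The lower bound comes from a determinant of theta functions.

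The rank zero input follows Mazur and Merel. Combining it with heights goes back to Demjanenko and Manin, and Parent [Pa2] combined it with Mumford's principle. Section 5 uses interpolation determinants in the style of Laurent and a zero estimate in the style of Masser–Wüstholz and Philippon. Its conclusion is an arithmetic analogue of the volume bounds of Hwang and To [HT].

**Notation.** From now on $N$ exceeds a large absolute constant, and all implied constants are absolute. Fix $\overline{\mathbb Q}\subset\mathbb C$, and put $e(z)=e^{2\pi iz}$ and $\sigma(n)=\sum_{a\mid n}a$.

Let $\Gamma=\Gamma_1(N)$ and $X=X_1(N)_{\mathbb Q}$, with Jacobian $J$. A non-cuspidal point $x\in X(\overline{\mathbb Q})$ is a pair $(E_x,P_x)$ with $P_x$ of order $N$. The point $\tau$ of the upper half plane gives $(\mathbb C/(\mathbb Z+\mathbb Z\tau),1/N)$. The map $j:X\to\mathbb P^1$ has degree $\nu\asymp N^2$. There are $O(N^{5/4})$ cusps, and their widths divide $N$.

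Sums $\sum_v$ run over the places of a sufficiently large number field $F$, with weights $[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Put $h(x)=\sum_v\log^+|j(x)|_v$.

Let $[x]$ be the class of $x-\nu^{-1}j^*(\infty)$ in $J(\overline{\mathbb Q})\otimes\mathbb R$, and extend this linearly to divisors. Fibres of $j$ have class $0$. So do cusps, by the Manin–Drinfeld theorem. We write $\langle x,y\rangle$ for the Néron–Tate pairing of $[x]$ and $[y]$, and $\|x\|^2=\langle x,x\rangle$.

## 2. Green functions

Let $X_v$ be the Riemann surface or Berkovich curve attached to $X$ over $\mathbb C_v$. We use potential theory on $X_v$ (see [Th] for finite $v$), normalized by $dd^c\log|f|=\delta_{\operatorname{div}f}$.

On $\mathbb P^1$, let $\mu_0$ be the Haar probability measure of the unit circle if $v\mid\infty$, and the Dirac mass at the Gauss point otherwise. Its Green function is
$$g_0(a,b)=\log^+|a|+\log^+|b|-\log|a-b|,\qquad g_0(a,\infty)=\log^+|a|.$$
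Put $\mu_v=\nu^{-1}j^*\mu_0$. Let $g_v$ be the symmetric function on $X_v\times X_v$ with
$$dd^cg_v(\cdot,y)=\mu_v-\delta_y,\qquad \int g_v(\cdot,y)\,d\mu_v=0.$$
Extend it bilinearly to divisors. Comparing Laplacians and means gives, for a nonzero rational function $f$,
$$g_v(z,j^*b)=g_0(j(z),b),\qquad \log|f(z)|_v=\int\log|f|_v\,d\mu_v-g_v(z,\operatorname{div}f).\tag{1}$$

Put $i(x,y)=\sum_vg_v(x,y)$ for $x\ne y$. On divisors of degree zero with disjoint supports, $g_v$ is Néron's local symbol. For such divisors, Néron's formula [Gr] reads
$$\langle D,D'\rangle=-i(D,D'),\tag{2}$$
which fixes our normalization of the positive definite Néron–Tate pairing.

**Lemma 3.** *We have $g_v\ge-\eta_v$ on $X_v\times X_v$, where $\eta_v=C(\log N)/\nu$ if $v\mid\infty$ (with $C$ absolute), $\eta_v=8(\log p)/\nu$ if $v\mid p\mid N$, and $\eta_v=0$ otherwise. Hence*
$$i(x,y)\ge-\eta,\qquad \eta:=\sum_v\eta_v\ll(\log N)/\nu .$$

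*Proof.* In each variable, $g_v$ is superharmonic off the support of $\mu_v$. By the minimum principle it suffices to treat $x,y\in\operatorname{supp}\mu_v$.

*The case $v\nmid N\infty$.* By good reduction the support is a single point, and $g_v$ vanishes there.

*The case $v\mid p\mid N$.* Let $p^a\,\|\,N$. Choose a multiple $N_0\ge3$ of $N/p^a$ prime to $p$, and let $X'$ be a geometric component of $X(p^aN_0)$. Define $\nu',\mu',g'$ on $X'$ as above. Each value of $g_v$ is a sum of $\nu'/\nu$ values of $g'$, so it suffices to prove $\nu'g'\ge-8\log p$.

By [KM, 5.1.1, 10.9.1, 13.7.6], $X'$ has a regular model over $W(\overline{\mathbb F}_p)[\zeta_{p^a}]$ that is finite over the $j$-line. Its special fibre is reduced and has $n=p^a+p^{a-1}$ components $C_i$, permuted transitively by the covering group. Each component passes through all of the
$$s=(p-1)\,\#\mathrm{SL}_2(\mathbb Z/N_0)/24$$
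supersingular points. Thus $\mu'$ is the uniform measure on the corresponding points $\xi_1,\dots,\xi_n$.

Fix $l$. Let $\Phi=\sum a_iC_i$ be the vertical $\mathbb Q$-divisor with $\Phi\cdot C_i=1/n-\delta_{il}$ and $\sum a_i=0$. Then $g'(\cdot,\xi_l)$ is the model function of $\Phi$, so $g'(\xi_i,\xi_l)=a_i\log p/\varphi(p^a)$. If $a_i$ is the least coefficient, then
$$\frac1n\ge\Phi\cdot C_i=\sum_{m\ne i}(C_i\cdot C_m)(a_m-a_i)\ge-sna_i .$$
Therefore
$$\nu'g'\ge-\frac{\nu'\log p}{\varphi(p^a)sn^2}=-\frac{12p}{p^2-1}\log p\ge-8\log p.$$

*The case $v\mid\infty$.* We use Elkies's heat kernel argument. Let $p_t>0$ be the hyperbolic heat kernel of $Y_1(N)(\mathbb C)$, whose area is $V=\pi\nu/3$. The sum of $p_t(x,\cdot)$ over a fibre of $j$ is the heat kernel of level one. In particular $p_1(x,x)\ll1$ when $|j(x)|=1$. Selberg's spectral gap $3/16$ [Se] then gives
$$|p_t(x,y)-1/V|\ll e^{-3t/16}\qquad(t\ge1,\ x,y\in\operatorname{supp}\mu_v).$$
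Let $G=2\pi\int_0^\infty(p_t-1/V)\,dt$. Use positivity of $p_t$ for $t\le11\log N$ and the last bound for larger $t$. This gives $G(x,y)\ge-O(\log N)/\nu$.

Put $\overline G(x)=\int G(x,\cdot)\,d\mu_v$. The function $G(\cdot,y)-\overline G$ has $dd^c$ equal to $\mu_v-\delta_y$ away from the cusps. It is square integrable, so it extends harmonically across them. Hence
$$g_v(x,y)=G(x,y)-\overline G(x)-\overline G(y)+\int\overline G\,d\mu_v .$$
Finally, $\nu\overline G$ is the pull-back of the same function in level one, so it is $O(1)$ on $\operatorname{supp}\mu_v$. ∎

**Lemma 4.** *Let $x\neq y$ be non-cuspidal points and $\mathfrak c$ a cusp. Then*
$$\langle x,y\rangle=\frac{h(x)+h(y)}\nu-i(x,y),\qquad i(x,\mathfrak c)=\frac{h(x)}\nu.\tag{3}$$
*If $j(x)\ne0,1728$, then*
$$\|x\|^2=\frac{2h(x)}\nu-\sum_v\rho_v(x),\qquad\rho_v(x):=\lim_{z\to x}\big(g_v(z,x)+\log|j(z)-j(x)|_v\big).\tag{4}$$

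*Proof.* Let $\zeta\ne j(x),j(y)$ be a root of unity. Apply (2) to $D=x-\nu^{-1}j^*\zeta$, with $D'=y-\nu^{-1}j^*\infty$ or $D'=\mathfrak c-\nu^{-1}j^*\infty$. Then (1) and the product formula give (3).

Next let $D_x=j^*(j(x))-x$. By (1), $i(x,D_x)=2h(x)-\sum_v\rho_v(x)$. Since $[D_x]=-[x]$, formula (3) gives
$$-\|x\|^2=2h(x)(\nu-1)/\nu-i(x,D_x),$$
which is (4). ∎

## 3. The winding operator

Let $M_n$ be the set of integer $2\times2$ matrices of determinant $n$. Write $(c_\gamma,d_\gamma)$ for the bottom row of $\gamma$. For $f\in S_2(\Gamma)$, put $(f|\gamma)(\tau)=\det\gamma\,(c_\gamma\tau+d_\gamma)^{-2}f(\gamma\tau)$.

The Hecke correspondence $T_n$ is $\tau\mapsto\sum\gamma\tau$, where $\gamma$ runs over the classes in $\Gamma\backslash M_n$ with first column $\equiv(1,0)\bmod N$. In modular terms,
$$T_n(E,P)=\sum_C(E/C,P),$$
over the subgroups $C$ of order $n$ with $C\cap\langle P\rangle=0$. It is defined over $\mathbb Q$, and both its degrees are at most $\sigma(n)$. By functoriality of the Néron–Tate pairing, its operator norm is at most $\sigma(n)$. It induces the usual Hecke operator on $S_2(\Gamma)$, and the Fourier coefficients satisfy $a_m(T_nf)=a_n(T_mf)$.

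For $t\in\mathbb Z/N$, define a correspondence on $X_{\overline{\mathbb Q}}$ by
$$K_{n,t}:\ \tau\longmapsto\sum_{\gamma\in\Gamma\backslash M_n,\ d_\gamma\equiv t}\gamma(N\tau).$$
It is well defined because right multiplication by $\operatorname{diag}(N,1)\,\Gamma\operatorname{diag}(N,1)^{-1}$ preserves second columns modulo $N$. Since $-1\notin\Gamma$,
$$\sum_tK_{n,t}(E,P)=2\sum_{C}j^*\big(j(E'/C)\big),\tag{5}$$
where $E'=E/\langle P\rangle$ and $C$ runs over the $\sigma(n)$ subgroups of $E'$ of order $n$.

All these correspondences preserve cusps, so they commute with $x\mapsto[x]$. Put
$$K_n=\sum_t\cos(2\pi t/N)\,K_{n,t}\in\operatorname{End}(J_{\overline{\mathbb Q}})\otimes\mathbb R.$$

**Proposition 5.** *For every $Y>0$ and every $u\in J(\mathbb Q)\otimes\mathbb R$,*
$$\sum_{n\ge1}\frac{e^{-2\pi n/Y}}n\,T_nu=\frac1N\sum_{n\ge1}\frac{e^{-2\pi nY/N}}n\,K_nu .$$

*Proof.* The algebra $\operatorname{End}(J_{\overline{\mathbb Q}})\otimes\mathbb R$ acts faithfully on $S_2(\Gamma)$, so identities in it can be checked on cusp forms. We have
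$$a_m\Big(\sum_n\frac{e^{-2\pi n/Y}}nT_nf\Big)=2\pi\int_{1/Y}^\infty(T_mf)(it)\,dt.\tag{6}$$
As $Y\to\infty$, the operator on the left therefore tends to an element $\mathcal L$ of the real Hecke algebra, with $a_m(\mathcal Lf)=L(T_mf,1)$.

*Step 1: $\mathcal Lu=0$.* Over $\mathbb Q$, $J$ is isogenous to a product of the abelian varieties $A_f$ attached to newforms $f$ of level dividing $N$. The condition $L(f,1)=0$ is invariant under Galois conjugation [Sh]. So some idempotent $\epsilon$ of the rational Hecke algebra projects $S_2(\Gamma)$ onto the span of the forms $f(a\tau)$ with $L(f,1)=0$. This span is stable under every $T_m$, and $L(\cdot,1)$ vanishes on it. Hence $\mathcal L\epsilon=0$.

Kato's theorem [Ka, Cor. 14.3] says that $A_f(\mathbb Q)$ is finite when $L(A_f,1)\neq0$. Hence $(1-\epsilon)u=0$, and so $\mathcal Lu=0$.

*Step 2: a reciprocity formula.* Let $S=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and
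$$R_nf=\sum_{\gamma\in\Gamma\backslash M_n}e(-d_\gamma/N)\,f|\gamma.$$
Pairing $\gamma$ with $-\gamma$ shows that $(K_nf)(\tau)=N(R_nf)(N\tau)$. Write $\operatorname{cf}_n$ for the coefficient of $e(n\tau/N)$. We claim that
$$\operatorname{cf}_n\big((T_mf)|S\big)=N^{-1}\operatorname{cf}_m(R_nf)=N^{-2}a_m(K_nf).\tag{7}$$
Only the first equality needs proof.

For $\alpha\in\mathrm{SL}_2(\mathbb Z)$, write $f|\alpha=\sum_lb_\alpha(l)e(l\tau/N)$, with $b_\alpha(l)=0$ for $l\notin\mathbb Z$. The matrices
$$\gamma=\alpha\begin{pmatrix}A&B\\0&D\end{pmatrix},\qquad\alpha\in\Gamma\backslash\mathrm{SL}_2(\mathbb Z),\quad AD=m,\quad A>0,\quad0\le B<DN,$$
represent each class of $\Gamma\backslash M_m$ exactly $N$ times. For them,
$$\operatorname{cf}_n(f|\gamma)=\frac AD\,b_\alpha(nD/A)\,e\Big(\frac{nB}{AN}\Big).$$

The classes occurring in $(T_mf)|S$ are those with second column $\equiv(-1,0)$, that is, with $(B,D)\equiv(-d_\alpha,c_\alpha)\bmod N$. The sum over these $B$ vanishes unless $A\mid n$. So $\operatorname{cf}_n((T_mf)|S)=\Sigma/N$, where
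$$\Sigma=\sum_{A\mid(m,n)}A\sum_{\alpha:\ c_\alpha\equiv m/A}b_\alpha(mn/A^2)\,e\Big(-\frac{nd_\alpha}{AN}\Big).$$

To compute $\operatorname{cf}_m(R_nf)$, exchange $m$ and $n$ in the parametrization and insert the weight $e(-(c_\alpha B+d_\alpha D)/N)$. The sum over $B$ is now $DN$ if $A\mid m$ and $c_\alpha\equiv m/A\bmod N$, and is $0$ otherwise. The result is $\Sigma$. This proves (7).

*Step 3.* By (7),
$$2\pi\int_0^{1/Y}(T_mf)(it)\,dt=-2\pi\int_Y^\infty\big((T_mf)|S\big)(it)\,dt=-\frac1N\sum_n\frac{e^{-2\pi nY/N}}n\,a_m(K_nf).$$
Adding (6) shows that $\mathcal L$ is the difference of the two operators in the statement. Step 1 finishes the proof. ∎

## 4. Self-intersections and linked points

Say that $y$ is *linked* to $x$ if there are an isogeny $\lambda:E_x\to E_y$ and an integer $r\ge1$ with
$$\lambda(P_x)=rP_y,\qquad\deg\lambda\le N/100,\qquad r^2\le N/100.$$
The determinant of §5 can vanish at such pairs, so we treat them directly, one place at a time.

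**Proposition 6.** *Let $x$ be a non-cuspidal point with $j(x)\ne0,1728$, and put $\mathcal E=N^{-3/4}h(x)+\log N$.*

(a) $\|x\|^2\ge h(x)/6-O(\mathcal E)$.

(b) *If $y\neq x$ is linked to $x$, then $i(x,y)\le O(\mathcal E)$.*

*Proof.* In (a), take $y=x$, $r=1$ and $\lambda=\mathrm{id}$. In both parts put $M=Nr\deg\lambda$. Define
$$c_v=\sum_{\mathfrak c}\big(g_v(x,\mathfrak c)+\eta_v\big),\qquad\beta_v=\tfrac23\log|j(x)|_v+\tfrac12\log|j(x)-1728|_v-\tfrac16\log^+|j(x)|_v.$$
Each term of $c_v$ is nonnegative, and $\sum_vc_v\ll\mathcal E$ by (3). The product formula gives $\sum_v\beta_v=-h(x)/6$. By (4), it suffices to prove, in (a) and (b) respectively,
$$\rho_v(x)\le\beta_v+c_v+\nu\eta_v+\varepsilon_v,\qquad g_v(x,y)\le c_v+\nu\eta_v+\varepsilon_v,\tag{8}$$
where $\varepsilon_v=-24\log|M|_v$ for finite $v$, and $\varepsilon_v=O(\log N)$ for $v\mid\infty$.

We use two tools. First, (1) and Lemma 3 give
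$$g_v(z,y)\le g_0(j(z),j(y))+\nu\eta_v\qquad(z\in X_v).\tag{9}$$
Second, let $\iota$ be an analytic map from the closed unit disc to $X_v$. Suppose that $\iota(0)=x$, that $(j\iota)'(0)\neq0$, and that $\iota(s)=y$ implies $s=0$. Put
$$B_\iota=\sup_b\int g_0(j\iota(s),b)\,d\mu_0(s).$$
The function $g_v(\iota(s),x)+\log|s|$ in (a), and the function $g_v(\iota(s),y)$ in (b), is subharmonic. So (9) gives, respectively,
$$\rho_v(x)\le B_\iota+\nu\eta_v+\log|(j\iota)'(0)|,\qquad g_v(x,y)\le B_\iota+\nu\eta_v.\tag{10}$$

**Case 1: $v$ is finite and $|j(x)|>1$.** By Tate uniformization, the component $U$ of $\{|j|>1\}$ containing $x$ is an open unit disc centred at a cusp $\mathfrak c$. It has a coordinate $t$ such that $t^w$ is the Tate parameter $q$, where $w$ is the width of $\mathfrak c$. Its boundary point $\xi$ lies over the Gauss point. Harmonic functions on $U$ are constant, so for $z\in X(\mathbb C_v)$,
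$$g_v(x,z)=g_v(\xi,z)-\mathbf 1_U(z)\log|t(x)-t(z)|,\qquad-\eta_v\le g_v(\xi,z)\le\nu\eta_v .$$
Taking $z=\mathfrak c$ gives $-\log|t(x)|\le c_v$. Since $\log|t\,dj/dt|\le\log|j|=\beta_v$ at $x$, the first bound in (8) follows.

For the second we may assume $y\in U$, and it suffices to show that $|1-t(y)/t(x)|\ge|M|$. This is clear if $|t(x)|\ne|t(y)|$. Otherwise, note that the isogeny $\lambda$ of Tate curves gives $q_x^a=q_y^b$ with $ab=\deg\lambda$. Equal absolute values force $a=b$. So $t(y)/t(x)$ is an $M$-th root of unity $\zeta\ne1$, and $1-\zeta$ divides $M$.

**Case 2: $v$ is finite and $|j(x)|\le1$.** Let $O\subset\mathbb C_v$ be a discrete valuation ring finite over $W(\overline{\mathbb F}_p)$, enlarged as needed, over which $E=E_x$ has good reduction. Fix $\pi\in O$ with $0<|\pi|<1$.

The universal deformation of the special fibre has one parameter $T$, and $E$ corresponds to some value $T_0$. Substitute $T=T_0+M^2\pi s$. This gives an elliptic curve $E_s$ over $A=O\langle s\rangle$ which equals $E$ modulo $M^2\pi$.

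For $n\mid M$, in the formal group we have $[n](M\pi z)=nM\pi(z+\pi z^2(\cdots))$. So $[n]$ maps $\widehat E_s(M\pi A)$ bijectively onto $\widehat E_s(nM\pi A)$, and the same holds in each fibre. In particular:

$(*)$ A point killed by $M$ and congruent to $0$ modulo $M\pi$ is $0$.

By smoothness, lift $P_x\bmod M^2\pi$ to a section $P'$ of $E_s$. By the bijection above, $NP'=NP''$ for some $P''\in\widehat E_s(M\pi A)$. The section $P_s=P'-P''$ is killed by $N$ and is congruent to $P_x$ modulo $M\pi$. By $(*)$, it has exact order $N$ in every fibre, and $P_0=P_x$. Put $\iota(s)=(E_s,P_s)$.

Suppose that $\iota(s)=y$, so that $\lambda$ is an isogeny $E\to E_s$. Over $O/M\pi$ the two curves coincide, and the endomorphism $\lambda-r$ kills $P_x$. If this endomorphism is nonzero, it is an isogeny [KM, 2.4.2] of degree
$$m\le(\sqrt{\deg\lambda}+r)^2<N.$$
Composing with its dual gives $mP_x\equiv0$, contrary to $(*)$. So $\lambda\equiv r\bmod M\pi$. By $(*)$ again, $\lambda$ kills $E[r]$. Then $\lambda/r:E\to E_s$ is an isomorphism lifting the identity of the special fibre. Universality forces $s=0$.

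The Kodaira–Spencer isomorphism shows that $dj/dT$ is a unit times $c_4^2c_6$, where $c_4,c_6$ are the usual Weierstrass invariants. Hence $0<|(j\iota)'(0)|\le e^{\beta_v}$.

The deformation disc is finite over the residue disc of the $j$-line, of degree half the number of automorphisms of the special fibre [KM, §8.2]. This degree is at most $12$. So one of the coefficients of $s,\dots,s^{12}$ in $j\iota(s)$ has absolute value at least $|M^2\pi|^{12}$. Hence $B_\iota\le-12\log|M^2\pi|$. Apply (10) and let $|\pi|\to1$ to obtain (8).

**Archimedean separation.** For $v\mid\infty$, write $x=\alpha\tau$, with $\alpha\in\mathrm{SL}_2(\mathbb Z)$ and $\tau$ in the standard fundamental domain. On that domain
$$|j'|=2\pi|j|^{2/3}|j-1728|^{1/2}|\Delta|^{1/6},\qquad|\Delta|^{-1}\asymp\max(1,|j|),$$
so $\log|j'(\tau)|=\beta_v+O(1)$. We claim:

$(**)$ If $\alpha\tau'$ is linked to $x$ and $|\tau'-\tau|\le1/N$, then $\tau'=\tau$.

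The point $x$ is $(\mathbb C/(\mathbb Z+\mathbb Z\tau),(c_\alpha\tau+d_\alpha)/N)$, and similarly for $\alpha\tau'$. The real-linear map $R$ with $R1=1$ and $R\tau=\tau'$ identifies these as real tori with a marked point. It is within $O(1/N)$ of the identity. So $Q=R^{-1}\lambda$ is an endomorphism of the lattice $\mathbb Z+\mathbb Z\tau$, of operator norm at most $2\sqrt{\deg\lambda}$.

The map $Q-r$ kills a point of order $N$ on the torus, so $N$ divides $\det(Q-r)$. But $|\det(Q-r)|\le9N/100$. Hence $r$ is an eigenvalue of $Q$.

Choose an oriented basis of the lattice with $Q\omega_1=r\omega_1$ and $Q\omega_2=b\omega_1+r'\omega_2$. Put $z=\omega_2/\omega_1$ and $z'=R\omega_2/R\omega_1$. Since $\lambda$ is complex-linear, $z=(r'z'+b)/r$. The pair $(z,z')$ is an $\mathrm{SL}_2(\mathbb Z)$-translate of $(\tau,\tau')$. Hence $\operatorname{Im}z\le\operatorname{Im}\tau$, and
$$\frac{|z-z'|}{\sqrt{\operatorname{Im}z\operatorname{Im}z'}}=\frac{|\tau-\tau'|}{\sqrt{\operatorname{Im}\tau\operatorname{Im}\tau'}}\le\frac2{N\operatorname{Im}\tau}.$$
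Thus $r'/r=\operatorname{Im}z/\operatorname{Im}z'=1+O(1/N)$, which forces $r'=r$. The left side is then at least $|b|/(r\operatorname{Im}\tau)$, which forces $b=0$. This proves $(**)$.

**Case 3: $v\mid\infty$ and $\operatorname{Im}\tau\le3$.** By $(**)$, we may apply (10) to $\iota(s)=\alpha(\tau+s/N)$. It remains to check that $B_\iota\ll\log N$.

For large $|b|$ the integrand is bounded. For bounded $b$, the functions $z\mapsto j(\tau+z)-b$ form a compact family of nonzero holomorphic functions. Each therefore has $O(1)$ zeros $z_l$ in $|z|\le1/2$, and has absolute value $\gg\prod_l|z-z_l|$ on $|z|\le1/4$. The mean of $-\log|z-z_l|$ on $|z|=1/N$ is at most $\log N$.

**Case 4: $v\mid\infty$ and $\operatorname{Im}\tau>3$.** The image of $\alpha\{\operatorname{Im}\ge2\}$, together with its cusp $\mathfrak c$ of width $w$, is a closed disc $U$ disjoint from $\operatorname{supp}\mu_v$. It has coordinate $t=e(\tau/w)$ and radius $e^{-4\pi/w}$. By Poisson–Jensen,
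$$g_v(x,z)=\int_{\partial U}g_v(\cdot,z)\,d\omega_x+G_U(x,z),$$
where $\omega_x$ is harmonic measure and $G_U$ is the Green function of $U$, extended by zero.

The image of $\omega_x$ on the circle $|q|=e^{-4\pi}$ is harmonic measure from a point with $|q|\le e^{-6\pi}$, so it has bounded density. By Lemma 3 and (9), the integral lies between $-\eta_v$ and $\nu\eta_v+O(1)$.

Taking $z=\mathfrak c$ gives $-\log|t(x)|\le c_v+O(1)$. For $z\in U$ we have $G_U(x,z)\le\log(2/|t(x)-t(z)|)$. Moreover $|t\,dj/dt|=w|j'(\tau)|/2\pi$ at $x$. In (b), if $y\in U$, then $(**)$ gives $|1-t(y)/t(x)|\gg1/(Nw)$. Both bounds in (8) follow. ∎

## 5. A determinant of theta functions

From now on let $k=2\lfloor N^{1/3}/20\rfloor$.

**Proposition 7.** *Let $x,x'$ be non-cuspidal points. At least one of the following holds.*

(i) *For all $m\le k/8$, every point of $T_mx'$ is linked to $x$.*

(ii) *For all $m\le k/8$, the point $x$ does not occur in $T_mx'$, and*
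$$\sum_{m\le k/8}\frac1m\sum_{y\in T_mx'}\big(i(x,y)+\eta\big)\ll\frac{h(x)+h(x')+\log N}k .$$

*Proof.* For $a\in\mathbb Z/k$, put
$$\theta_a(\tau,z)=\sum_{n\equiv a\ (k)}e\Big(\frac{n^2\tau}{2k}+nz\Big).$$
These form a basis of the sections of a line bundle of degree $k$ on $E_\tau=\mathbb C/(\mathbb Z+\mathbb Z\tau)$. The products $\theta_a(\tau,z)\theta_b(\tau',z')$ form a basis of the sections of the product bundle $\mathcal M$ on $E_\tau\times E_{\tau'}$, and $\mathcal M^2=2k^2$. For a set $I\subset\{0,\dots,N-1\}$ of size $k^2$, put
$$F_I(\tau,\tau')=\det\big(\theta_a(\tau,t/N)\,\theta_b(\tau',t/N)\big)_{(a,b),\ t\in I}.$$

**Step 1: if every $F_I$ vanishes at $(x,x')$, then (i) holds.** In this case some effective divisor $Z$ in the class of $\mathcal M$ on $E_x\times E_{x'}$ contains the group $G=\langle(P_x,P_{x'})\rangle$, of order $N$.

Let $C$ be an irreducible component of $Z$. If $C\not\subset Z+g$ for some $g\in G$, then $\#(C\cap G)\le C\cdot\mathcal M$, because $Z+g$ also contains $G$. Such components contain at most $2k^2<N$ points of $G$ in total. So some component $C$ meets $G$ and has all its $G$-translates inside $Z$. After translating, we may assume $0\in C$.

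Let $G_0$ be the stabilizer of $C$ in $G$, and let $s=[G:G_0]$. Then
$$s\,(C\cdot\mathcal M)\le2k^2 .$$
Suppose that $C^2>0$. Since $C$ is pulled back from the quotient by $G_0$, we have $\#G_0\le C^2$. Also $C^2\le C\cdot\mathcal M$, because effective divisors on an abelian surface are nef. This gives $N\le2k^2$, which is false. So $C^2=0$, and $C$ is an elliptic subgroup.

Now $C$ contains $(sP_x,sP_{x'})$, and both coordinates are nonzero. So its projections $p_1,p_2$ are isogenies, say of degrees $d_1,d_2$. As $C\cdot\mathcal M=k(d_1+d_2)$, we have $s(d_1+d_2)\le2k$.

The isogeny $s\,p_2\hat p_1:E_x\to E_{x'}$ has degree $s^2d_1d_2\le k^2$. It sends $P_x$ to $rP_{x'}$, where $r=sd_1\le2k$. For $y\in T_mx'$, compose it with the degree $m$ isogeny taking $P_{x'}$ to $P_y$. The result has degree at most $k^3/8\le N/100$, so $y$ is linked to $x$.

In the remaining steps, fix $F=F_I$ not vanishing at $(x,x')$. We prove (ii).

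**Step 2: the size of $F$.** Let $\gamma\in\mathrm{SL}_2(\mathbb Z)$ have bottom row $(c,d)$, and let $q=e(\tau)$. The transformation law of theta functions [EZ, §5] gives
$$\theta_a(\gamma\tau,t/N)=(c\tau+d)^{1/2}\,e\Big(\frac{kcdt^2}{2N^2}\Big)\sum_{a'}\varrho(\gamma)_{aa'}\,\vartheta^\gamma_{a',t}(\tau),$$
$$\vartheta^\gamma_{a,t}(\tau)=\sum_{n\equiv a\ (k)}e(ntd/N)\,q^{(n+kct/N)^2/2k}.$$
Here the matrix $\varrho(\gamma)$ is independent of $t$ and $\tau$, and its determinant is an $8k$-th root of unity. If $\gamma\in\Gamma$, a shift of $n$ shows that $\vartheta^\gamma_{a,t}$ is $\theta_a(\tau,t/N)$ times an $N$-th root of unity independent of $a$. So, with $\kappa=8kN^2$, the function
$$f(\tau,\tau')=\big(F(\tau,\tau')^{24}\,\Delta(\tau)^{-k^2}\Delta(\tau')^{-k^2}\big)^\kappa$$
is invariant under $\Gamma\times\Gamma$. Its translates under $\mathrm{SL}_2(\mathbb Z)^2$ are
$$f(\gamma\tau,\gamma'\tau')=\Big(\det\big(\vartheta^\gamma_{a,t}(\tau)\vartheta^{\gamma'}_{b,t}(\tau')\big)^{24}\Delta(\tau)^{-k^2}\Delta(\tau')^{-k^2}\Big)^\kappa.\tag{11}$$

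The $l$-th elementary symmetric function of these translates has level one. Its expansion lies in $(qq')^{-l\kappa k^2}\mathbb Z[\zeta_N][[q,q']]$. It is therefore a polynomial in $j(\tau),j(\tau')$ over $\mathbb Z[\zeta_N]$, of degree at most $l\kappa k^2$ in each variable. Thus $f$ is a regular function on $Y_1(N)^2$ defined over $\overline{\mathbb Q}$. Bounding the roots of a monic polynomial by its coefficients gives, for finite $v$,
$$\log|f(z,x')|_v\le\kappa k^2\big(\log^+|j(z)|_v+\log^+|j(x')|_v\big).\tag{12}$$

For $v\mid\infty$, the same bound holds with $O(\log k)$ added inside the bracket. To see this, take $\tau,\tau'$ in the fundamental domain. The absolute values of the terms of each series $\vartheta$ sum to at most $2$. By Hadamard's inequality, the determinant in (11) is at most $(4k)^{k^2}$. Also $|\Delta|^{-1}\ll\max(1,|j|)$. Galois conjugation only changes the roots of unity in the series, so this bounds the roots of every conjugate of the monic polynomial.

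**Step 3: if $m\le k/8$ and $y\in T_mx'$, then $F(\cdot,x')$ vanishes at $y$ to order at least $k^3/(8m)$.** Let $\tau_0$ and $\tau'$ represent $y$ and $x'$. Consider the threefold formed by the surfaces $E_\tau\times E_{\tau'}$ for $\tau$ near $\tau_0$. Its central fibre contains the graph $B$ of the degree $m$ isogeny $E_{x'}\to E_y$ taking $P_{x'}$ to $P_y$. Every section $z=z'=t/N$ meets $B$. We have $\mathcal M\cdot B=\beta:=k(m+1)$.

Let $\mathcal J$ be the ideal of $B$ in the threefold. The conormal bundle $\mathcal J/\mathcal J^2$ is an extension of two trivial line bundles: the conormal bundle of $B$ in the fibre, and that of the fibre in the threefold. So $\mathcal J^l/\mathcal J^{l+1}$ has a filtration with $l+1$ trivial quotients. Hence, for every $n\ge1$,
$$h^0(\mathcal M/\mathcal J^n\mathcal M)\le\beta\,n(n+1)/2 .$$

Let $\mathcal O=\mathbb C\{\tau-\tau_0\}$, and let $\Lambda$ be the free $\mathcal O$-module on the $k^2$ products $\theta_a\theta_b$. Evaluation along the sections indexed by $I$ is a map $\Lambda\to\mathcal O^I$ with determinant $F(\cdot,\tau')$. It sends elements lying in $\mathcal J^n\mathcal M$ into $(\tau-\tau_0)^n\mathcal O^I$. So its image modulo $(\tau-\tau_0)^n$ has length at most $\beta n(n+1)/2$.

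The order of the determinant is the length of the cokernel, which is therefore at least $nk^2-\beta n(n+1)/2$. Take $n=\lfloor k/(m+1)\rfloor$, so that $\beta n\le k^2$. The order is then at least $(n-1)k^2/2\ge k^3/(8m)$.

**Step 4: conclusion.** By (12), the divisor
$$D=\operatorname{div}f(\cdot,x')+\kappa k^2j^*(\infty)$$
is effective. It has degree $\kappa k^2\nu$ and does not contain $x$. Sum the second formula of (1) over all $v$, and use the product formula and Step 2. This gives
$$i(x,D)\le\kappa k^2\big(h(x)+h(x')+O(\log k)\big).$$
Since $\nu\eta\ll\log N$, we obtain
$$\sum_{y\in D}\big(i(x,y)+\eta\big)\le\kappa k^2\big(h(x)+h(x')+O(\log N)\big).\tag{13}$$
Points are counted with multiplicity, and every term is nonnegative by Lemma 3.

No point $y$ occurs twice in $\sum_{m\le k/8}T_mx'$. Otherwise two distinct isogenies of degree at most $k/8$ would send $P_{x'}$ to $P_y$. Their difference would be an isogeny of degree less than $N$ killing $P_{x'}$.

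Step 3 therefore gives
$$D\ge\sum_{m\le k/8}\frac{3\kappa k^3}m\,T_mx'.$$
Together with (13), this proves (ii). ∎

## 6. Proof of Theorem 1

We need a known lower bound for the height, which follows from the method of Hindry and Silverman [HS].

**Lemma 8.** *If $x$ is non-cuspidal of degree $d$, then $N\ll d\,(h(x)+\log N)$.*

*Proof.* The pair $(E_x,P_x)$ is defined over $\mathbb Q(x)$. Fix an archimedean place $v_0$ of this field, and divide the period parallelogram there into $24^2$ equal cells. One cell contains a set of $s\ge N/576$ distinct multiples of $P_x$.

Pass to an extension over which $E_x$ is semistable. Let $\Sigma_v$ be the sum of the Néron local heights of $Q-Q'$ over ordered pairs of distinct points $Q,Q'$ of this set. The lemmas of Elkies and Hindry–Silverman, as stated in [Pe, §3], give
$$\Sigma_v\ge-\frac s{12}\log^+|j(x)|_v-\mathbf 1_{v\mid\infty}\Big(\frac s2\log s+\frac{16s}5\Big)$$
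for all $v$, and $\Sigma_v\ge s(s-1)/288$ for $v\mid v_0$. The places above $v_0$ have total weight at least $1/d$. The points are torsion, so $\sum_v\Sigma_v=0$. The lemma follows. ∎

It suffices to prove Theorem 1 for large $N$, since decreasing $c_0$ then covers the remaining values. Suppose that a non-cuspidal point $x$ has degree
$$d\le c_0N^{1/3}/\log N,$$
where $c_0\le1$ is small.

Curves with integral $j$-invariant satisfy $N\ll d\log2d$ [HS]. So $E_x$ does not have complex multiplication.

Put $h=h(x)$ and $H=\|x\|^2$. Lemma 8 and Proposition 6(a) give
$$H\ge h/7,\qquad h\gg N^{2/3}\log N.\tag{14}$$
The conjugates $x_1=x,x_2,\dots,x_d$ all have the same values of $h$ and $H$. Let
$$u=\sum_l[x_l]\in J(\mathbb Q)\otimes\mathbb R,\qquad Y=\frac k{8\log N},\qquad w_m=\frac{e^{-2\pi m/Y}}m.$$
We pair both sides of Proposition 5 with $[x]$. We will use the bound $\sum_n\sigma(n)n^{-1}e^{-n/L}\ll L$, valid for $L\ge1$.

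**The left side.** First take $m\le k/8$, and expand $\langle T_mu,x\rangle$ as the sum of $\langle y,x\rangle$ over all $l$ and all $y\in T_mx_l$.

The terms with $y=x$ are positive. The one with $l=m=1$ contributes $e^{-2\pi/Y}H$.

For $y\ne x$, formula (3) gives $\langle y,x\rangle\ge-i(x,y)$. For each $l$, apply Proposition 7 to $(x,x_l)$, and use Proposition 6(b) in alternative (i). In either alternative,
$$\sum_{m\le k/8}w_m\sum_{y\in T_mx_l,\ y\ne x}i(x,y)\le O\Big(\frac hk+Y\big(N^{-3/4}h+\log N\big)\Big).$$
We have $d/k\ll1/\log N$ and $dY\ll N^{2/3}/\log^2N$. By (14), the sum of these bounds over $l$ is $o(H)$ as $N\to\infty$.

For $m>k/8=Y\log N$, use the operator norm bound $|\langle T_mu,x\rangle|\le\sigma(m)\,dH$. These terms contribute $O(dHYN^{-\pi})=o(H)$. Hence
$$\sum_mw_m\langle T_mu,x\rangle\ge(1-o(1))H.\tag{15}$$

**The right side.** Fix $l$ and $n$, and let $D=\sum_tK_{n,t}x_l$. By (5), $D$ is a sum of fibres of $j$. So $[D]=0$ and $\deg D=2\nu\sigma(n)$.

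The point $x$ occurs in $D$ with multiplicity at most $2$. Indeed, $j$ is unramified at $x$, and two isogenies of equal degree between curves without complex multiplication have the same kernel.

For each $y\in D$, the curve $E_y$ is isogenous to $E_{x_l}$ by an isogeny of degree $Nn$. Faltings's isogeny inequality (see [Paz] for the version with $j$-invariants) gives $h(y)\ll h+\log(Nn)$. For $y\neq x$, formula (3) and Lemma 3 then give the one-sided bound
$$\langle y,x\rangle\le O\big((h+\log Nn)/\nu\big).$$
Since $\sum_{y\in D}\langle y,x\rangle=0$, this controls the absolute values as well:
$$|\langle K_n[x_l],x\rangle|\le\sum_{y\in D}|\langle y,x\rangle|=2\sum_{y\in D}\max(\langle y,x\rangle,0)\ll\sigma(n)\,(H+\log n).$$
Summing over $l$ and $n$ gives
$$\frac1N\sum_n\frac{e^{-2\pi nY/N}}n\,|\langle K_nu,x\rangle|\ll\frac dN\cdot\frac NY\,H\ll c_0H.\tag{16}$$

By Proposition 5, the bounds (15) and (16) give $1-o(1)\le O(c_0)$, with an absolute implied constant. This is false when $c_0$ is small and $N$ is large. Theorem 1 follows. ∎
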